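# Polynomial approximation in compact Lie groups via sums of squares

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Weierstrass theorem for polynomial maps with values in a compact simple Lie group $G$ or one of its homogeneous spaces. There is an explicit power of two $\nu(G)$ such that polynomial maps on $S^n$ are constant if $n\ge\nu(G)$, and dense among null-homotopic maps if $n<\nu(G)$. We obtain the corresponding dichotomy for maps between simple Lie groups, apart from some cases with source $E_7$ or $E_8$. We also prove an approximation theorem on every compact nonsingular real variety. The proofs rest on a procedure that turns sums of squares of rational functions into orthogonal matrices without denominators.

## 1. Introduction

### 1.1. History

The Weierstrass theorem approximates a continuous map into a vector space by polynomial maps. When the target is a compact real algebraic set, the approximating polynomials must satisfy nonlinear identities, and there may be very few of them. Wood [Woo68] proved that every polynomial map $S^n\to S^m$ is constant if a power of two lies in $(m,n]$. The classical nonconstant examples are built from quadratic maps, whose possible dimensions were found by Yiu [Yiu94]. The first case decided by neither result is $S^{48}\to S^{47}$; see [Tot07, CL22]. For Grassmannians see [GG02], for self-maps of spheres see [WP26], and for a survey see [ABH26, §2.3].

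Two approximation theorems are closest to our subject. Pressley and Segal [PS86, §3.5] showed that polynomial loops are dense in the loop group of a compact semisimple Lie group. Bochnak and Kucharz [BK22] showed that a map into a homogeneous space can be approximated by regular maps once it is homotopic to a regular map. The first theorem has a one-dimensional source, and the second allows denominators. We treat sources of any dimension and allow no denominators.

### 1.2. Results

A *simple group* will mean a compact connected Lie group with simple Lie algebra. An *orbit* of $G$ is an orbit of positive dimension in a real representation. Examples are $G$ itself, spheres, Grassmannians and flag manifolds. Define $\nu(G)$ as follows.

| Lie algebra | $\nu(G)$ |
|---|---|
| $\mathfrak{so}(l)$, $l=3$ or $l\ge5$ | least power of two $\ge l$ |
| $\mathfrak{su}(l)$, $l\ge 2$ | least power of two $\ge 2l$ |
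| $\mathfrak{sp}(l)$, $l\ge1$ | least power of two $\ge 4l$ |
| $\mathfrak g_2$ | $8$ |
| $\mathfrak f_4,\mathfrak e_6,\mathfrak e_7,\mathfrak e_8$ | $32$ |

We say that $(X,Y)$ has the *Weierstrass property* if every continuous map $X\to Y$ that is homotopic to a polynomial map is a uniform limit of polynomial maps $X\to Y$. This covers all null-homotopic maps.

**Theorem 1.1.** *Let $Y$ be an orbit of a simple group $G$, and let $n\ge1$.*

1. *If $n<\nu(G)$, then $(S^n,Y)$ has the Weierstrass property.*
2. *If $n\ge\nu(G)$, then every polynomial map $S^n\to Y$ is constant.*

For example, polynomial maps $S^{31}\to F_4$ approximate every null-homotopic map, while polynomial maps $S^{32}\to E_8$ are constant.

**Theorem 1.2.** *Let $H$ and $G$ be simple groups and $Y$ an orbit of $G$.*

1. *If $\nu(H)\le\nu(G)$ and $H$ is not of type $E_7$ or $E_8$, then $(H,Y)$ has the Weierstrass property. The same holds for type $E_7$ if $\nu(G)\ge128$, and for type $E_8$ if $\nu(G)\ge256$.*
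2. *If $\nu(H)>\nu(G)$, then every polynomial map $H\to Y$ is constant.*

We do not decide the remaining cases with source $E_7$ or $E_8$.

The Pythagoras number $\operatorname{py}(K)$ of a field $K$ is the least number of squares needed to express every sum of squares in $K$.

**Theorem 1.3.** *Let $X$ be a compact nonsingular irreducible real algebraic set of dimension $d\ge1$, and $Y$ an orbit of a simple group $G$. If*
$$\nu(G)\ge \operatorname{py}(\mathbb R(X))+2,$$
*and in particular if $\nu(G)>2^d$, then $(X,Y)$ has the Weierstrass property. Consequently every continuous map $X\to S^m$ with $m\ge2^d$ is a uniform limit of polynomial maps.*

The existence statements all come from one algebraic result, whose hypothesis allows arbitrary denominators.

**Theorem 1.4.** *Let $X$ be an irreducible real algebraic set and $k\ge3$. Suppose that $\mathbb R(X)$ is algebraic over $\mathbb R(y_1,\dots,y_N)$, where the $y_i$ are nonconstant polynomials and each $1-y_i^2$ is a sum of $k-2$ squares in $\mathbb R(X)$. Then for every nonzero $h\in\mathbb R[X]$ there is a polynomial map $\gamma\colon X\to SO(k)$ with $\gamma\equiv1\pmod h$ and $\gamma\ne1$.*

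### 1.3. Strategy of the proof

Call $h$ *clearable* if a matrix $\gamma$ as in Theorem 1.4 exists; we will use a pointed version of this notion.

A rational expression of $1-y^2$ as a sum of squares gives rational rotations that are congruent to $1$ modulo arbitrarily high powers of $1+y^2$. They share a fixed denominator $b$. If $b$ is clearable after $1+y^2$ has been inverted, a commutator cancels both denominators. This use of commutators is familiar from localization methods in algebraic $K$-theory [Sus77, Bak91].

The difficulty is that nothing is known about $b$. We resolve it in Lemma 3.5 by showing that the functions $f$ for which $1+f^2$ is clearable form a ring. The reason is the identity
$$\operatorname{Im}\big((f^2+i)(g^2+i)\big)=f^2+g^2 .$$
It follows that every denominator is clearable once the elements $1+y_i^2$ are inverted. We then remove these elements one at a time.

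Approximation follows by a Lie algebra argument of the kind used for loops in [PS86]. The constancy statements combine Wood's leading term argument with results of Kempf, Pfister and Semenov.

### 1.4. Structure of the paper

Section 2 collects facts on sums of squares, rotations and the invariant $\nu$. Section 3 proves Theorem 1.4. Section 4 passes from separation of points to approximation, and Section 5 proves Theorems 1.1–1.3. Section 6 describes what is left open. Section 7 contains two proofs that use the classification of simple groups.

**Notation and Convention.**

- For a real algebraic set $X$, we write $\mathbb R[X]$ for its ring of polynomial functions. If $X$ is irreducible, $\mathbb R(X)$ is the fraction field.
- The polynomial functions on a compact Lie group are its real matrix coefficients. Thus homomorphisms are polynomial, and a polynomial function invariant under a central subgroup descends to the quotient.
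- Vectors over a ring are columns, $|v|^2=v^Tv$, and $[a,b]=aba^{-1}b^{-1}$.

## 2. Preliminaries on sums of squares and rotations

### 2.1. Sums of squares

A real polynomial in one variable that is positive on $\mathbb R$ is a sum of two squares of polynomials. We also use the following results.

**Theorem 2.1** (Artin, Pfister; see [Lam05, Ch. X–XI], [BCR98, Ch. 6]).

1. *If $r$ is a power of two, the sums of $r$ squares in a field are closed under multiplication.*
2. *If $r\le n$ is a power of two, the sum of $r$ squares is anisotropic over the fraction field of $\mathbb R[t_0,\dots,t_n]/(t_0^2+\dots+t_n^2)$.*
3. *If $X$ is an irreducible real algebraic set of dimension $d$, every polynomial that is nonnegative on $X$ is a sum of squares in $\mathbb R(X)$. Moreover $\operatorname{py}(\mathbb R(X))\le2^d$.*

**Theorem 2.2** (Panin [Pan09]). *Let $\mathcal O$ be a regular local ring containing $\mathbb Q$. A unit of $\mathcal O$ that is a sum of $m$ squares in the fraction field is a sum of $m$ squares in $\mathcal O$.*

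### 2.2. Rotations

Let $k\ge3$. The quotient of $SO(k)$ by its center is a nonabelian simple abstract group, except for $k=4$, where it is $SO(3)\times SO(3)$. Call an element of $SO(k)$ *full* if its image in every simple factor of this quotient is nontrivial.

**Lemma 2.3.**

1. *A nontrivial rotation of a plane, extended by the identity, is full.*
2. *If $a$ and $b$ are full, then $[a,cbc^{-1}]$ is full for some $c\in SO(k)$.*
3. *A normal subgroup of $SO(k)$ containing a full element equals $SO(k)$.*

*Proof.* A rotation as in (1) is not $\pm1$. For $k=4$, it acts on each of $\Lambda^\pm\mathbb R^4$ as a rotation through the same angle. This proves (1).

In a nonabelian simple group, a nontrivial element cannot centralize a nontrivial conjugacy class. Applying this in each factor gives (2).

A subgroup as in (3) surjects onto the quotient by the center. It therefore contains the commutator subgroup, which is $SO(k)$. ∎

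For orthogonal matrices $g,\delta$ over a commutative ring,
$$[g,\delta]-1=\big((g-1)(\delta-1)-(\delta-1)(g-1)\big)\,g^T\delta^T. \tag{2.1}$$

Let $R$ be a commutative $\mathbb R$-algebra. Take $\beta\in R^2$ and $a\in R^{k-2}$ with $|\beta|^2+|a|^2=1$. Put $v_\pm=(\beta,\pm a)$ and
$$g(\beta,a)=(1-2v_+v_+^T)(1-2v_-v_-^T)\in SO_k(R).$$

**Lemma 2.4.** *The entries of $g(\beta,a)-1$ are polynomials in $\beta$ and $a$ whose monomials have degree $1$, $2$ or $3$ in $a$. If $R=\mathbb R$ and both $\beta$ and $a$ are nonzero, then $g(\beta,a)$ is full.*

*Proof.* Each of the two factors is an involution, so
$$g(\beta,a)-1=4\,(1-2v_+v_+^T)\begin{pmatrix}0&\beta a^T\\ a\beta^T&0\end{pmatrix}.$$
This gives the first assertion. In the second, $v_+$ and $v_-$ are linearly independent, so the product of their reflections is a nontrivial plane rotation. ∎

### 2.3. The invariant $\nu$

The next two propositions are proved in Section 7.

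**Proposition 2.5.** *Let $G$ be a simple group, and $L\supset\mathbb R$ a field over which the sum of $\nu(G)$ squares is anisotropic. Then the algebraic group $G_L$ has no nontrivial cocharacter.*

**Proposition 2.6.** *Let $G$ be a simple group.*

1. *There is a nonconstant polynomial map $S^{\nu(G)/2}\to G$.*
2. *There is a nonconstant polynomial map $G\to S^m$, where $m=111$ for type $E_7$, $m=247$ for type $E_8$, and $m<\nu(G)$ otherwise.*

For even $r$ we will also use the surjective Hopf map
$$S^{r+1}\to S^r,\qquad (z_0,z)\mapsto(|z_0|^2-|z|^2,\ 2\bar z_0z),\qquad (z_0,z)\in\mathbb C\times\mathbb C^{r/2}. \tag{2.2}$$

## 3. Clearing denominators

Fix $k\ge3$, an irreducible real algebraic set $X$ and a point $p\in X$. Put $A=\mathbb R[X]$, and let $\mathcal O$ be the local ring at $p$. In this section $R$ denotes a ring with $A\subset R\subset\mathcal O$, and
$$R^\circ=\{h\in R: h(p)\ne0\}.$$

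**Definition 3.1.** An element $h\in R^\circ$ is *clearable in $R$* if there is $\gamma\in SO_k(R)$ such that $\gamma-1\in hM_k(R)$ and $\gamma(p)$ is full.

### 3.1. Removing one denominator

**Lemma 3.2.** *The elements clearable in $R$ include $1$ and are closed under taking products and divisors.*

*Proof.* A full constant matrix clears $1$, and the assertion on divisors is immediate. Suppose that $\gamma$ and $\gamma'$ clear $h$ and $h'$. By Lemma 2.3, we may conjugate $\gamma'$ by a constant so that $[\gamma,\gamma'](p)$ is full. By (2.1), this commutator clears $hh'$. ∎

**Lemma 3.3.** *Let $u,b,h\in R^\circ$. Suppose that for every $M\ge0$ there is $g_M\in SO_k(\mathcal O)$ such that $g_M(p)$ is full and*
$$b(g_M-1)\in u^MM_k(R).$$
*If $bh$ is clearable in $R[1/u]$, then $h$ is clearable in $R$.*

*Proof.* By Lemma 3.2, the element $b^2h$ is clearable in $R[1/u]$. Hence there are $\delta\in SO_k(R[1/u])$ and $l\ge0$ such that $\delta(p)$ is full and
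$$u^l(\delta-1)\in b^2hM_k(R).$$
Put $g=g_{2l}$. Conjugating $\delta$ by a constant preserves the displayed condition, so we may assume that $[g,\delta](p)$ is full. The matrices $bg^T$ and $u^l\delta^T$ have entries in $R$. Thus (2.1) gives
$$[g,\delta]-1\in \frac{u^{2l}}{b}\cdot\frac{b^2h}{u^l}\cdot\frac1b\cdot\frac1{u^l}\,M_k(R)=hM_k(R).\qquad ∎$$

Taking $b=1$ and using Lemma 3.2, we obtain for $u,h\in R^\circ$:

> **(3.1)** If $u$ is clearable in $R$ and $h$ is clearable in $R[1/u]$, then $h$ is clearable in $R$.

Sums of squares enter through the following lemma.

**Lemma 3.4.** *Let $y\in R$ satisfy $y(p)\ne\pm1$, and suppose that $1-y^2$ is a sum of $k-2$ squares in $\mathcal O$. Put $u=1+y^2$. If every element of $R^\circ$ is clearable in $R[1/u]$, then every element of $R^\circ$ is clearable in $R$.*

*Proof.* Write $1-y^2=|s|^2$ with $s\in\mathcal O^{k-2}$, so that $s(p)\ne0$. Choose $e\in R^\circ$ with $es\in R^{k-2}$.

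For $M\ge0$ put $\alpha(T)=2^{-M-1}(1+T^2)^M$. The polynomial $1-\alpha(T)^2(1-T^2)$ is at least $3/4$ on $[-1,1]$ and at least $1$ elsewhere. So it equals $|\beta(T)|^2$ for some $\beta\in\mathbb R[T]^2$. Set
$$g_M=g\big(\beta(y),\alpha(y)s\big).$$
By Lemma 2.4, the matrix $g_M(p)$ is full and $e^3(g_M-1)\in u^MM_k(R)$. Now apply Lemma 3.3 with $b=e^3$, which does not depend on $M$. ∎

### 3.2. A closure property

**Lemma 3.5.** *Assume that every element clearable in $R$ is a unit of $R$. Then*
$$B=\{f\in R: 1+f^2\in R^\times\}$$
*is an $\mathbb R$-subalgebra of $R$, and every $f\in B$ with $f(p)\ne0$ is a unit of $R$.*

*Proof.* *Step 1: polynomials in one element.* Let $f\in B$, and let $\phi\in\mathbb R[T]$ satisfy $\phi(f(p))\ne0$. Choose $M$ and $\epsilon>0$ such that $(1+T^2)^{2M}-\epsilon^2\phi(T)^2$ is positive on $\mathbb R$. Write this polynomial as $|\psi(T)|^2$ with $\psi\in\mathbb R[T]^2$. Apply Lemma 2.4 to
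$$\beta=\frac{\psi(f)}{(1+f^2)^M},\qquad a=\Big(\frac{\epsilon\phi(f)}{(1+f^2)^M},0,\dots,0\Big).$$
It shows that $\phi(f)$ is clearable, hence a unit.

Taking $\phi=T$ proves the last assertion of the lemma. Applying the result to $1+\phi^2$ shows that $\phi(f)\in B$ for every $\phi\in\mathbb R[T]$.

*Step 2: quotients.* Let $f,g\in B$ with $g(p)\ne0$. In $R\otimes_{\mathbb R}\mathbb C$ put
$$w=(f^2+i)(g^2+i).$$
By Step 1, $w\bar w=(1+f^4)(1+g^4)$ is a unit. Multiplication by $w/\bar w$ is therefore an element of $SO_2(R)\subset SO_k(R)$. We have
$$\frac w{\bar w}-1=\frac{2i}{\bar w}\,(f^2+g^2),$$
and this does not vanish at $p$. Thus $f^2+g^2$ is clearable, hence a unit. Since $g$ is a unit, so is $1+(f/g)^2$. Therefore $f/g\in B$.

*Step 3: sums and products.* For $f,g$ as in Step 2, the elements $1/g$, $fg=f/(1/g)$ and $f+g=(1+f/g)g$ all lie in $B$. If instead $g(p)=0$, put $g_1=g+1$. Then $f+g=(f-1)+g_1$ lies in $B$, so $B$ is closed under addition. Finally $fg=fg_1-f$ lies in $B$. ∎

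### 3.3. Proof of Theorem 1.4

We first prove a pointed statement.

**Proposition 3.6.** *Let $x_1,\dots,x_l$ generate $A$, and let $y_1,\dots,y_N\in A$ satisfy the following conditions.*

- *(a) Each $1-y_i^2$ is nonzero at $p$ and is a sum of $k-2$ squares in $\mathcal O$.*
- *(b) Each $1+x_j^2$ divides, in $A$, an element of $\mathbb R[y_1,\dots,y_N]$ that is nonzero at $p$.*

*Then every element of $A^\circ$ is clearable in $A$.*

*Proof.* Put $u_i=1+y_i^2$ and $R_i=A[1/(u_1\cdots u_i)]$, with $R_0=A$. By Lemma 3.4 and descending induction on $i$, it suffices to show that every element of $R_N^\circ$ is clearable in $R_N$.

Let $S$ be the multiplicative set of elements clearable in $R_N$, and put $R=S^{-1}R_N$. Suppose that $h/s$ is clearable in $R$, with $h\in R_N^\circ$ and $s\in S$. A matrix clearing it involves only finitely many denominators. So $h$ is clearable in $R_N[1/u]$ for some $u\in S$. By (3.1) we have $h\in S$, and $h/s$ is a unit. Thus Lemma 3.5 applies to $R$.

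The algebra $B$ of that lemma contains every $y_i$, and hence contains $\mathbb R[y_1,\dots,y_N]$. By (b), each $1+x_j^2$ divides a unit of $R$. Therefore $x_j\in B$, and $A\subset B$. It follows that all elements of $A^\circ$ are units of $R$, so $R=\mathcal O$.

Every element of $R_N^\circ$ is now a unit of $S^{-1}R_N$. It thus divides an element of $S$, and it is clearable by Lemma 3.2. ∎

*Proof of Theorem 1.4.* We show that (a) and (b) hold for all $p$ in a nonempty Zariski open subset of $X$. This is clear for (a).

For (b), let $P\in\mathbb R[y_1,\dots,y_N][T]$ be the minimal polynomial of $x_j$ over $\mathbb R(y_1,\dots,y_N)$, with its denominators cleared. Let $a+bT$ be its remainder modulo $T^2+1$. This remainder is nonzero, because $P$ is irreducible over that field and $x_j^2\ne-1$. Hence $a^2+b^2$ is a nonzero function on $X$. Modulo $1+x_j^2$ we have
$$a^2+b^2\equiv(a+bx_j)(a-bx_j)\equiv P(x_j)(a-bx_j)=0.$$
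So (b) holds for $x_j$ wherever $a^2+b^2$ is nonzero.

Now choose $p$ in the resulting open set with $h(p)\ne0$, and apply Proposition 3.6. ∎

Call a real algebraic set $X$ *$k$-flexible* if polynomial maps $X\to S^{k-1}$ can take arbitrary prescribed values at any two distinct points.

**Corollary 3.7.** *An irreducible real algebraic set $X$ is $k$-flexible in each of the following cases.*

1. *The hypotheses of Proposition 3.6 can be met at every point of $X$.*
2. *The hypotheses of Theorem 1.4 hold, and the polynomial automorphisms of $X$ act transitively.*

*Proof.* In both cases the conclusion of Proposition 3.6 holds at every point. Let $p\ne p'$. The values $\gamma(p)$ of polynomial maps $\gamma\colon X\to SO(k)$ with $\gamma(p')=1$ form a normal subgroup of $SO(k)$. Clearing a polynomial that vanishes at $p'$ but not at $p$ shows that this subgroup contains a full element. By Lemma 2.3 it is all of $SO(k)$.

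Given unit vectors $v,v'$, choose such a $\gamma$ with $\gamma(p)v'=v$. The map $x\mapsto\gamma(x)v'$ has the required values. ∎

## 4. Separation of points and approximation

**Proposition 4.1.** *Let $X$ be a compact $k$-flexible real algebraic set, and $G$ a simple group admitting a nonconstant polynomial map $S^{k-1}\to G$. Then $(X,Y)$ has the Weierstrass property for every orbit $Y$ of $G$.*

*Proof.* Let $\Gamma$ be the group of polynomial maps $X\to G$, and $\overline\Gamma$ its closure in $C(X,G)$.

Let $\phi\colon S^{k-1}\to G$ be a nonconstant polynomial map. Its image is connected and the center of $G$ is finite, so $\phi(v)\phi(v')^{-1}$ is noncentral for some $v,v'$. By flexibility, for any $p\ne p'$ there is $\gamma\in\Gamma$ with
$$\operatorname{Ad}\gamma(p)\ne\operatorname{Ad}\gamma(p'). \tag{4.1}$$

Define
$$\mathfrak l=\{\xi\in C(X,\mathfrak g):\exp(t\xi)\in\overline\Gamma\text{ for all }t\in\mathbb R\}.$$
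Embed $G$ in a matrix algebra. The Trotter product and commutator formulas, in the Banach algebra of continuous matrix functions on $X$, show that $\mathfrak l$ is a closed Lie subalgebra. It contains the constant maps and is stable under $\operatorname{Ad}\Gamma$.

The complexification of $\mathfrak g$ is simple, so $\operatorname{Ad}G$ spans $\operatorname{End}_{\mathbb R}(\mathfrak g)$ by Burnside's theorem. Hence $\mathfrak l=D\otimes\mathfrak g$ for a closed subspace $D\subset C(X,\mathbb R)$ containing $1$. Since $\mathfrak l$ is closed under brackets and $\mathfrak g$ is nonabelian, $D$ is an algebra. It contains the matrix entries of $\operatorname{Ad}\gamma$ for all $\gamma\in\Gamma$, so it separates points by (4.1). The Stone–Weierstrass theorem gives $D=C(X,\mathbb R)$.

Thus $\overline\Gamma$ contains a neighborhood of the identity in $C(X,G)$, and hence contains the identity component.

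Finally, let $f\colon X\to Y$ be homotopic to a polynomial map $f_0$. The map
$$G\times Y\to Y\times Y,\qquad (g,y)\mapsto(gy,y)$$
is a fiber bundle. Homotopy lifting gives $f=\gamma f_0$ with $\gamma$ in the identity component of $C(X,G)$. Approximating $\gamma$ by elements of $\Gamma$ approximates $f$ by polynomial maps. ∎

## 5. Polynomial approximation via sums of squares

Throughout this section, $Y$ is an orbit of a simple group $G$, and $\nu(G)=2r$. Thus $r\ge2$ is a power of two.

### 5.1. Proof of Theorem 1.1

**Lemma 5.1.** *For $1\le n<2r$, the sphere $S^n$ is $(r+2)$-flexible, and there is a nonconstant polynomial map $S^n\to G$.*

*Proof.* Flexibility passes to algebraic subsets, so for the first assertion we may take $n=2r-1$. Write a point of the sphere as $(a,b)\in\mathbb R^r\times\mathbb R^r$, and put $y=|a|^2-|b|^2$. By Theorem 2.1(1),
$$1-y^2=4|a|^2|b|^2$$
is a sum of $r$ squares of rational functions. The same holds for every rotation of $y$.

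Finitely many rotations of $y$ span the space of traceless quadratic forms. The algebra they generate contains the square of each coordinate, so $\mathbb R(S^n)$ is algebraic over it. Corollary 3.7(2) therefore applies with $k=r+2$.

Composing (2.2) with the map of Proposition 2.6(1) gives a nonconstant polynomial map $S^{r+1}\to G$. By flexibility, its composite with a suitable polynomial map $S^n\to S^{r+1}$ is nonconstant. ∎

Since $r+1<2r$, Theorem 1.1(1) follows from Lemma 5.1 and Proposition 4.1.

For Theorem 1.1(2), let $n\ge\nu(G)$, and let $V$ be the representation containing $Y$. Suppose that there is a nonconstant polynomial map $S^n\to Y$. Represent it by $f\in\mathbb R[t_0,\dots,t_n]\otimes V$ of minimal degree $e\ge1$.

By minimality, the leading form $f_e$ is not divisible by $|t|^2$. It therefore defines a nonzero vector $w\in V_L$, where $L$ is the fraction field of $\mathbb R[t]/(|t|^2)$.

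Let $P$ be a homogeneous $G$-invariant polynomial of positive degree on $V$, and let $c$ be its value on $Y$. Then $|t|^2-1$ divides $P(f)-c$. Comparing terms of degree $e\deg P$ shows that $|t|^2$ divides $P(f_e)$, so $P(w)=0$. As this holds for every such $P$, the closure of the geometric orbit of $w$ contains $0$.

The field $L$ is perfect. By Kempf's rational form of the Hilbert–Mumford criterion [Kem78, §4], there is a cocharacter $\lambda$ of $G_L$ with $\lim_{s\to0}\lambda(s)w=0$. It is nontrivial because $w\neq 0$. This contradicts Theorem 2.1(2) and Proposition 2.5. ∎

### 5.2. Proof of Theorem 1.2

(1) Under the stated hypotheses, Proposition 2.6(2) gives a nonconstant polynomial map $H\to S^m$ with $m<2r$. Lemma 5.1 and (2.2) then give a nonconstant polynomial map $H\to S^r$.

Let $y$ be a nonconstant coordinate of this map. Then $1-y^2$ is a sum of $r$ squares, and the same holds for every translate $x\mapsto y(axb)$. The differentials of these translates at the identity span a nonzero coadjoint-invariant subspace of $\mathfrak h^*$. Since $\mathfrak h$ is simple, they span $\mathfrak h^*$. So finitely many translates form a transcendence basis of $\mathbb R(H)$.

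By Corollary 3.7(2), the group $H$ is $(r+2)$-flexible. Now apply Lemma 5.1 and Proposition 4.1.

(2) Let $f\colon H\to Y$ be polynomial, and put $n=\nu(G)<\nu(H)$. Any two points $h,h'\in H$ lie in the image of a null-homotopic map $S^n\to H$. By Theorem 1.1(1), this map is a uniform limit of polynomial maps $\phi_j\colon S^n\to H$. By Theorem 1.1(2), each $f\circ\phi_j$ is constant. Passing to the limit gives $f(h)=f(h')$. ∎

### 5.3. Proof of Theorem 1.3

Put $k=\operatorname{py}(\mathbb R(X))+2$. Since $X$ is compact, we may choose generators $x_j$ of $\mathbb R[X]$ with $|x_j|<1$ on $X$.

By Theorem 2.1(3), each $1-x_j^2$ is a sum of $k-2$ squares in $\mathbb R(X)$. It is a unit in the regular local ring at every point of $X$. By Theorem 2.2, it is a sum of $k-2$ squares in each of these rings. Thus the hypotheses of Proposition 3.6 hold everywhere with $y_j=x_j$, and $X$ is $k$-flexible.

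Since $k-1<\nu(G)$, Lemma 5.1 and Proposition 4.1 give the Weierstrass property.

If $\nu(G)>2^d$, then $\nu(G)\ge2^{d+1}\ge2^d+2\ge k$, so the hypothesis holds.

For the last assertion, regard $S^m$ as an orbit of $SO(m+1)$, or of $SU(2)$ if $m=3$. In either case $\nu(G)>m\ge2^d$. Since $m>d$, every continuous map $X\to S^m$ is null-homotopic. ∎

## 6. The remaining cases

The cases missing from Theorem 1.2 would all follow from a positive answer to one question on sums of squares.

**Question 6.1.** Let $H$ be of type $E_7$ or $E_8$. Is there a nonconstant $y\in\mathbb R[H]$ such that $1-y^2$ is a sum of $30$ squares in $\mathbb R(H)$?

If there is, the argument of §5.2 shows that $H$ is $32$-flexible. Then $(H,Y)$ has the Weierstrass property whenever $\nu(G)\ge32$. Conversely, that conclusion gives a nonconstant polynomial map $H\to S^{16}$, and one of its coordinates is such a function $y$.

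Our theorems show that the closure of the set of polynomial maps is a union of homotopy classes containing the trivial one. They do not identify the other classes in this union.

## 7. Postponed proofs

We use standard facts on exceptional groups, for which see [Yok09]. These include the inclusions $SU(3)\subset G_2\subset SO(7)$ and $F_4\subset E_6\subset E_7\subset E_8$ of compact groups, with $E_6$ and $E_7$ simply connected.

### 7.1. Proof of Proposition 2.5

The existence of a nontrivial cocharacter is invariant under isogeny. If $G$ is classical or of type $G_2$, it is isogenous to a subgroup of $SO(\nu(G))$. A vector of nonzero weight for a cocharacter of $SO(\nu(G))_L$ is isotropic. This proves these cases.

It remains to treat the compact group $E_8$, which contains the other exceptional groups up to isogeny. We use three facts.

- The compact real form of $E_8$ has trivial Rost invariant [GS10, Sem16].
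- It splits over $L$ if and only if the sum of $32$ squares is hyperbolic over $L$ [Sem16].
- The Rost invariant has trivial kernel for split simply connected groups of types $D_4,\dots,D_7$, $E_6$ and $E_7$ [Gar01].

Suppose that $G_L$ has a nontrivial cocharacter, so that it has a proper parabolic subgroup. Its class in the Galois cohomology of the split group then comes from $H^1(L,M)$ for a proper split Levi subgroup $M$. Let $M'$ be the derived group of $M$. Since $M/M'$ is a split torus, the class comes from $H^1(L,M')$.

The group $M'$ is a product of groups $SL_j$ and at most one group from the third item above. That factor has Dynkin index one in $E_8$, so the corresponding class has trivial Rost invariant and is itself trivial. Thus $G_L$ is split. The sum of $32$ squares is then hyperbolic over $L$, contrary to the hypothesis. ∎

### 7.2. Proof of Proposition 2.6

(1) We may assume that $G$ is simply connected. It suffices to give a nonconstant polynomial map from a sphere of dimension at least $\nu(G)/2$. Indeed, we can restrict it to a great subsphere through two points where its values differ.

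For the classical groups, use the following maps.

- $S^{l-1}\to\operatorname{Spin}(l)$, $v\mapsto ve_1$, with the product taken in the Clifford algebra.
- $S^{2l-1}\to SU(l)$, $v\mapsto(1-2vv^*)(1-2e_1e_1^*)$.
- $S^{4l-1}\to Sp(l)$, $v\mapsto1+v(i-1)v^*$.

The case $SU(3)$ also covers $G_2$.

For the remaining groups it suffices to treat $F_4=\operatorname{Aut}(J)$, where $J$ is the Jordan algebra of hermitian $3\times3$ octonion matrices. Let $v=(t,u_1,u_2)\in\mathbb R\oplus\mathbb O^2$ be a unit vector. Its entries lie in an associative subalgebra, so $vv^*$ is an idempotent of $J$.

Put $a=1-2vv^*$, and let $L_a$ denote Jordan multiplication by $a$. Then $2L_a^2-1$ is the Peirce reflection associated with this idempotent, and it is an automorphism of $J$. This defines a polynomial map $S^{16}\to F_4$. It takes different values at $(1,0,0)$ and $(0,1,0)$.

(2) Again take $G$ simply connected. We construct a map invariant under the center, so that it descends to every quotient.

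Suppose that $G$ is not of type $E_6$. Choose a nontrivial representation $\pi\colon G\to SO(m+1)$. For classical groups take the standard real representation. For $G_2$, $F_4$, $E_7$ and $E_8$ take those of real dimensions $7$, $26$, $112$ and $248$. For noncentral $c\in G$, some column of $\pi(gcg^{-1})$ is a nonconstant function of $g$. It gives the required map to $S^m$.

The group $E_6$ acts irreducibly on $J\otimes\mathbb C$, preserving the determinant and the hermitian norm $\operatorname{tr}(z\circ\bar z)$. Put
$$z=g\cdot\operatorname{diag}(1,0,0),\qquad \tau=\operatorname{tr}z,\qquad x=\operatorname{Im}(\bar\tau z).$$
Then $x$ lies in the $26$-dimensional space of traceless elements of $J$.

The differential of the determinant vanishes at $z$. Evaluating it on the identity matrix gives $\operatorname{tr}(z^2)=\tau^2$. Therefore
$$\operatorname{tr}(x^2)=\tfrac12\big(|\tau|^2\operatorname{tr}(z\circ\bar z)-\operatorname{Re}(\bar\tau^2\operatorname{tr}(z^2))\big)=\tfrac12\big(|\tau|^2-|\tau|^4\big).$$
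It follows that
$$g\longmapsto\big(\sqrt8\,x,\ 2|\tau|^2-1\big)$$
is a polynomial map $E_6\to S^{26}$. It is invariant under the center, which acts by scalars of modulus one. It is nonconstant, because $|\tau|^2$ equals $1$ at the identity and has mean $3/27$ by Schur orthogonality. ∎
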